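\documentclass[12pt]{amsart}
\usepackage{enumerate, amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{conj}[equation]{Conjecture}

\theoremstyle{definition}
\newtheorem{conv}[equation]{Convention}
\newtheorem{nota}[equation]{Notation}
\newtheorem{defi}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{sit}[equation]{}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{{\mathcal O}}
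\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\hh}{{\mathsf h}}
\newcommand{\ii}{{\mathfrak i}}

\title{Unipotent group actions on non-degenerate hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The affine cones over del Pezzo surfaces of degree at most $3$ are known to be rigid, that is, to carry no effective $\G_a$-action. In this note we determine all rigid affine hypersurfaces whose equation is Newton non-degenerate at infinity. This includes the general irreducible polynomial with any prescribed set of monomials. There is no restriction on the dimension or on the singularities, and no grading is needed. Apart from variables occurring linearly, the only source of $\G_a$-actions turns out to be isotropic quadratic forms. As an application we decide which smooth ample divisors in products of projective spaces of dimensions at least two contain a cylinder.
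\end{abstract}

\subjclass[2020]{Primary 14R20; Secondary 14J70, 14M25, 14F43}
\keywords{affine hypersurface, additive group, cylinder, Newton polytope, algebraic cobordism}
\maketitle

\section{Introduction}\label{sec-intro}

The ground field $\kk$ is algebraically closed of characteristic zero. An affine variety is \emph{rigid} if it admits no effective $\G_a$-action. Equivalently, its coordinate ring has no nonzero locally nilpotent derivation (LND), or every unipotent group acts on it trivially.

Let $f\in\kk[x_1,\dots,x_N]$. A \emph{weight} is a nonzero vector $a\in\Z_{\ge0}^N$. We write $\deg_af$ for the weighted degree of $f$ and $f^a$ for its weighted homogeneous part of highest degree. We call $f$ \emph{non-degenerate} if, for every weight $a$, the polynomial $f^a$ and its partial derivatives have no common zero in the torus $\TT=(\kk^*)^N$; cf.\ \cite{Kou}. By Bertini's theorem, a general polynomial with a given set of monomials is non-degenerate. The hypersurface $\{f=0\}$ may well be non-normal.

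Kishimoto, Prokhorov and Zaidenberg \cite{KPZ} established the rigidity of the anticanonical cones over del Pezzo surfaces of degree $1$ and $2$. Cheltsov, Park and Won \cite{CPW} did the same in degree $3$, and Chitayat and Dubouloz \cite{CD} classified the rigid Pham--Brieskorn threefolds. These proofs rest on the birational geometry of surfaces; see the survey \cite{CPPZ}. In arbitrary dimension, complete answers are known for binomials \cite{Kik} and for trinomials with separated variables \cite{Arz, Gai}, where a torus acts with complexity at most one. All these results concern non-degenerate hypersurfaces. Here we treat the whole class.

Two definitions are needed. Suppose that $f$ has degree one in some variable $x$, so that $f=xg+p$ with $g$ and $p$ free of $x$. Then we delete $x$ from the list of variables and replace $f$ by $g$. We repeat this as long as possible. The outcome is a nonzero polynomial $g\in\kk[I]$, where $I$ is the set of variables that have not been deleted. We call it a \emph{core} of $f$. The set $I$ may be empty, and a variable of $I$ need not occur in $g$.

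A subset $S\subset I$ is \emph{isotropic} if $g$ has total degree $2$ in the variables of $S$ and its part $Q_S$ of degree $2$ in these variables, viewed as a quadratic form over the field $\kk(I\setminus S)$, has a non-trivial zero.

\begin{thm}\label{main}
Let $f\in\kk[x_1,\dots,x_N]$ be irreducible and non-degenerate, and let $g\in\kk[I]$ be any core of $f$. Then the following are equivalent.
\begin{enumerate}[\rm(i)]
\item The hypersurface $X=\{f=0\}$ admits an effective $\G_a$-action.
\item The polynomial $f$ is invariant under an effective $\G_a$-action on $\A^N$.
\item At least one of the following holds:
\begin{enumerate}[\rm(a)]
\item some variable of $I$ does not occur in $g$;
\item there is an isotropic set $S$ with $|S|\ge3$;
\item there is an isotropic set $S$ with $|S|=2$ such that some variable of $I\setminus S$ does not occur in $Q_S$.
\end{enumerate}
\end{enumerate}
\end{thm}

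\begin{cor}\label{cor-degree}
Let $f$ be irreducible and non-degenerate. If $f$ has degree $\ge2$ in each variable and total degree $\ge3$ in each pair of variables, then $\{f=0\}$ is rigid.
\end{cor}

\begin{proof}
The polynomial $f$ is its own core, it involves every variable, and it has no isotropic set with two or more elements.
\end{proof}

For $f=\sum x_i^{m_i}$ this is the statement conjectured in \cite{KZ}; see \cite[Conjecture 10.2]{Chi}. The corollary also applies, in general coordinates, to the cone over a smooth projective hypersurface of degree $\ge3$. Non-degeneracy cannot be omitted. Indeed, the quintic $z(xz-y^2)^2+2x^2y(xz-y^2)+x^5$ has degree $\ge3$ in each variable and is invariant under an effective $\G_a$-action on $\A^3$, see \cite{Fre}.

Recall that a \emph{cylinder} is an open subset of the form $C\times\A^1$. The next corollary takes into account all cylinders, and not only those which are vertical for some fibration in the sense of \cite{DK}.

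\begin{cor}\label{cor-product}
Let $Y\subset\PP^{n_1}\times\dots\times\PP^{n_r}$ be a smooth divisor of multidegree $(d_1,\dots,d_r)$, where $n_i\ge2$, $d_i\ge1$ and $\dim Y\ge3$. Then $Y$ contains a cylinder if and only if for some $i$ either $d_i=1$, or $d_i=2$ and the quadric bundle obtained by omitting the $i$th factor has a rational section.
\end{cor}

\begin{proof}
A hyperplane in $\PP^{n_i}_E$, or a smooth quadric with an $E$-point, contains $\A^{n_i-1}_E$. Applied to the generic fiber, this proves sufficiency.

Suppose that the condition fails. Let $f$ be the equation of $Y$, written in general coordinates on each factor. Then $Y$ is transversal to all products of coordinate subspaces, and in particular misses the coordinate points. The forms $f^a$ are the restrictions of $f$ to these products, so $f$ is non-degenerate. It is its own core and involves every variable. An isotropic set would consist of coordinates of a single factor with $d_i=2$, and would produce a rational section. By Theorem \ref{main} the affine hypersurface $X=\{f=0\}$ is rigid.

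Now $X$ is normal, and outside a subset of codimension $\ge2$ it is a $\G_m^r$-torsor over $Y$. By the Lefschetz theorem for $\Pic Y$ it is factorial. Assume that $Y$ contains a cylinder $C\times\A^1$. After shrinking $C$, its preimage is an affine open subset $C\times\G_m^r\times\A^1$ of $X$, hence a principal one, say $\{b\ne0\}$. The translation vector field along $\A^1$, multiplied by a high power of $b$, is a nonzero LND on $X$. This is a contradiction.
\end{proof}

In higher codimension we expect the following.

\begin{conj}
A complete intersection in $\A^N$ that is Newton non-degenerate at infinity is non-rigid if and only if its equations are invariant under an effective $\G_a$-action on $\A^N$.
\end{conj}

The elementary implications of Theorem \ref{main} are settled in Section \ref{sec-actions}. Sections \ref{sec-cobordism}--\ref{sec-criterion} lead to a criterion of rigidity, which is verified in Section \ref{sec-proof}. Let us describe the argument. Fix a general point $\eta\in X$ and consider the space $\cP$ of polynomial curves $\gamma(s)$ in $\A^N$ of bounded degree with $\gamma(0)=\eta$. The group $\G_m$ acts on $\cP$ by rescaling $s$. If $\G_a$ acts on $X$, then the orbit of $\eta$ and its rescalings form a line in $\cP$. The point is that this line is cut out by conditions on the Laurent expansion of $\gamma$ at $s=\infty$. We stratify the space of Laurent series on $X$ by the degrees of the coordinates. This expresses the equivariant class of the line as a sum of terms resembling multinomial coefficients. We compute these classes in algebraic cobordism, specialized to a formal group law of large height over $\F_2$. When (iii) fails, every term is divisible by the class of the origin of $\cP$, whereas the class of a line is not.

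\section{Construction of $\G_a$-actions}\label{sec-actions}

\begin{lem}\label{lem-lift}
Let $E$ be a field of characteristic zero and $g,p\in E[z_1,\dots,z_t]$. If $g$ is annihilated by a nonzero LND of $E[z]$ over $E$, then $xg+p$ is annihilated by a nonzero LND of $E[x,z]$ over $E$.
\end{lem}

\begin{proof}
If $g=0$, take $\partial/\partial x$. Otherwise let $\partial$ be the given derivation and take $g\partial-(\partial p)\,\partial/\partial x$.
\end{proof}

\begin{prop}\label{prop-easy}
In Theorem \textup{\ref{main}} we have \textup{(iii)}$\Rightarrow$\textup{(ii)}$\Rightarrow$\textup{(i)}.
\end{prop}

\begin{proof}
Assume (iii). By Lemma \ref{lem-lift} it suffices to annihilate $g$ by a nonzero LND of $\kk[I]$. In case (a) this is clear.

In case (b) let $E=\kk(I\setminus S)$. After an $E$-linear change of the variables of $S$ we have $g=v\ell+p$, where $\ell$ and $p$ are polynomials over $E$ in the other $|S|-1\ge2$ variables and $\deg\ell\le1$. A nonzero derivation with constant coefficients annihilates $\ell$, and Lemma \ref{lem-lift} applies.

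In case (c) let $z\in I\setminus S$ be absent from $Q_S$, and let $E=\kk(I\setminus(S\cup\{z\}))$. The form $Q_S$ is isotropic over $E(z)$, hence over $E$. In suitable $E$-linear coordinates $u,v$ we get
\[
g=v\,(cu+\beta(z))+p(u,z),\qquad c\in E,\quad\beta\in E[z].
\]
The coefficient of $v$ is annihilated by $\partial/\partial u$ if $c=0$, and by $c\,\partial/\partial z-\beta'(z)\,\partial/\partial u$ otherwise. Again Lemma \ref{lem-lift} applies. In both cases we conclude by clearing the denominators, which lie in the kernel.

Assume (ii), and divide the corresponding derivation by the highest power of $f$ that divides it. The result is an LND which annihilates $f$ and induces a nonzero LND on $X$.
\end{proof}

\section{Preliminaries on algebraic cobordism}\label{sec-cobordism}

\begin{sit}\label{facts}
We use the algebraic cobordism $\Omega_*$ of quasi-projective schemes over a field of characteristic zero. The following facts are proved in \cite{LM}, Chapters 3, 4 and 6.
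\begin{enumerate}[(i)]
\item There are projective push-forwards, smooth pull-backs, Chern class operators, and refined Gysin maps $\iota^!$ for regular embeddings $\iota$. Gysin maps are functorial. They commute with each other, with push-forwards and with smooth pull-backs, and they agree with ordinary pull-backs in transversal situations. The Gysin map for the zero locus of a section of a vector bundle, followed by the push-forward, is the top Chern class. Classes can be restricted to generic fibers, compatibly with push-forwards.
\item (Localization.) If $Y'\subset Y$ is closed, then the sequence $\Omega_*(Y')\to\Omega_*(Y)\to\Omega_*(Y\setminus Y')\to0$ is exact.
\item (Homotopy.) The pull-back to a torsor under a vector bundle is bijective. The projective bundle formula holds.
\item The cobordism ring of a field is the Lazard ring $\LL$. It is generated by the coefficients $a_{ij}$, of dimension $i+j-1$, of the universal formal group law. This law computes the first Chern class of a tensor product.
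\item (Degree formula.) The $\LL$-module $\Omega_*(Y)$ is generated by the classes of resolutions of the closed subvarieties of $Y$.
\end{enumerate}
\end{sit}

\begin{nota}
Let $q=2^n$, $n\ge1$. The Honda formal group law of height $n$ over $\F_2$ is congruent to $x+y$ modulo terms of degree $\ge q$, and its multiplication by $2$ is $x\mapsto x^q$; see \cite[Appendix A2]{Rav}. It defines a ring homomorphism $\LL\to\F_2$ that kills all classes of dimension $i$ with $0<i<q-1$. We put
\[
\hh(Y)=\Omega_*(Y)\otimes_\LL\F_2 .
\]
Fix also an integer $M\ge0$, and write $G=\G_m$. For a scheme $Y$ with a $G$-action and an ample linearized line bundle we let
\[
Y_G=\bigl(Y\times(\A^{M+1}\setminus0)\bigr)/G,\qquad\hh^G(Y)=\hh(Y_G).
\]
Properties (i)--(iii) carry over to $\hh^G$. These groups are modules over
\[
R=\hh^G(\mathrm{pt})=\F_2[\psi]/(\psi^{M+1}),
\]
where $\psi$ is the Chern class of the character of weight one.

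For a $G$-module $V$ we identify $\hh^G(V)$ with $R$. The class of a submodule $V'$ is the Euler class $e(V/V')$. For a closed invariant subset $Y\subset V$ we denote by
\[
\ii(Y)\subset R
\]
the image of the push-forward $\hh^G(Y)\to\hh^G(V)$. It is an ideal.
\end{nota}

\begin{sit}\label{factorials}
The Euler class $e_i$ of the character of weight $i\ge1$ is the $i$th multiple of $\psi$ in the formal group. We regard it as an element of $\F_2[[\psi]]$, and use the same letter for its image in $R$. We have
\[
\ord e_i=q^t\qquad\text{if } i=2^ti'\text{ with $i'$ odd}.
\]
Put $[i]!=e_1e_2\cdots e_i$, $[0]!=1$, and $[a]!=\prod_j[a_j]!$ for $a\in\Z^N_{\ge0}$. Then
\[
\ord[i]!=i+\sum_{t\ge1}(q^t-q^{t-1})\lfloor i/2^t\rfloor .
\]
Consequently $[i]!\,[j]!$ divides $[i+j]!$.
\end{sit}

\begin{lem}\label{lem-restrict}
Let $V'\subset V$ be an invariant affine subspace, made into a $G$-module by choosing a fixed point as its origin. Then $\ii(Y)\subset\ii(Y\cap V')$. In particular, if $V'$ is a line of weight $m\ge1$ not contained in $Y$, then $\ii(Y)\subset(e_m)$.
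\end{lem}

\begin{proof}
The pull-back $\hh^G(V)\to\hh^G(V')$ is the identity of $R$, and the refined Gysin map takes classes on $Y$ to classes on $Y\cap V'$. If $V'$ is a line as in the statement, then $Y\cap V'$ is contained in its origin.
\end{proof}

\begin{lem}\label{lem-aniso}
Let $G$ act on $\A^r\times\A^t$ with weight $m\ge1$ on the first factor and trivially on the second. Let $Q$ be a quadratic form on $\A^r$ with coefficients in $\kk[\A^t]$ which is anisotropic over $E=\kk(\A^t)$. If $q>r$, then $\ii(\{Q=0\})\subset(e_m^r)$.
\end{lem}

\begin{proof}
Restriction to the generic point of $\A^t$ does not change $R$, so we may work over $E$. Let $Y\subset\PP^{r-1}_E$ be the quadric $Q=0$.

We claim that the push-forward $\hh(Y)\to\hh(\PP^{r-1}_E)$ vanishes. By \ref{facts}(v), the image of the degree map $\hh(Y)\to\hh(\Spec E)=\F_2$ is spanned by degrees of closed points of $Y$ and by classes of varieties of dimensions $1,\dots,r-2$. The former are even by Springer's theorem \cite{Spr}, and the latter vanish since $r-2<q-1$. So this degree map is zero. Let $\xi=\sum c_iH^i$ come from $Y$, where $H$ is the hyperplane class. Then all classes $\xi H^j$ have degree zero. If $i$ were the least index with $c_i\neq0$, then $\xi H^{r-1-i}$ would have degree $c_i$. Hence $\xi=0$, as claimed.

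Let $Y'\subset\A^r_E\setminus0$ be the punctured cone over $Y$. The scheme $(\A^r_E\setminus0)_G$ is the complement of the zero section in a line bundle over $\PP^{r-1}_E\times\PP^M_E$, and $Y'_G$ is its part over $Y\times\PP^M_E$. By localization and homotopy, the $R$-module $\hh^G(Y')$ is generated by pull-backs from $\hh(Y)$. By the claim, it maps to zero in $\hh^G(\A^r_E\setminus0)=R/(e_m^r)$.
\end{proof}

\section{Orbits in the space of Laurent series}\label{sec-orbits}

\begin{conv}
In this section $f$ is irreducible, and $X=\{f=0\}\subset\A^N$ meets $\TT$ and carries an effective $\G_a$-action. Non-degeneracy is not used here.
\end{conv}

\begin{nota}\label{nota-cylinder}
Let $B\subset\kk[X]$ be the ring of invariants. By the local slice theorem \cite{Fre} there are $b\in B\setminus0$ and $r\in\kk[X]$ such that $\kk[X]_b=B_b[r]$. Thus $X_b=C\times\A^1$, where $C=\Spec B_b$. Shrinking $C$, we find $b_1,\dots,b_{N-2}\in B$ that define an \'etale map $C\to\A^{N-2}$. We lift these functions to polynomials and consider
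\[
\Psi=(f,b_1,\dots,b_{N-2},r):\A^N\to\A^N .
\]
The Jacobian $\Delta$ of $\Psi$ has no zero on $X_b$, so its restriction to $X_b$ is a unit of $B_b$.

Choose $\eta\in X_b\cap\TT$. Let $\gamma_0(s)\in\kk[s]^N$ be the orbit of $\eta$, parameterized so that
\[
\Psi(\gamma_0(s))=\Psi(\eta)+(0,\dots,0,s).
\]
The matrix $\Gamma=d\Psi(\gamma_0(s))$ belongs to $\GL_N(\kk[s])$. Fix an integer $\delta\ge1$ that bounds the degrees of the entries of $\Gamma^{-1}$, and also the degrees in $r$ of $x_1,\dots,x_N\in B_b[r]$.
\end{nota}

Put $\cO=\kk[[s^{-1}]]$ and $\cK=\kk((s^{-1}))$. For a finite local $\kk$-algebra $\Lambda$ put $\cO_\Lambda=\Lambda\otimes\cO$ and $\cK_\Lambda=\Lambda\otimes\cK$. A \emph{deformation} of $\gamma_0$ is an element $\gamma\in\cK_\Lambda^N$ that reduces to $\gamma_0$. The map $\Psi$ is \'etale at the $\cK$-point $\gamma_0$. Hence $\gamma\mapsto\Psi(\gamma)$ is a bijection between the deformations of $\gamma_0$ and those of $\Psi(\gamma_0)$. Given $L\ge0$, we call $\gamma$ \emph{admissible} if
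\begin{equation}\label{eq-admissible}
f(\gamma)\in s^{-L-1}\cO_\Lambda,\qquad b_j(\gamma)\in\cO_\Lambda\quad(1\le j\le N-2),\qquad r(\gamma)\in s\,\cO_\Lambda .
\end{equation}

\begin{lem}\label{lem-bounded}
There is an $L$ such that, for every $\Lambda$, all admissible deformations of $\gamma_0$ lie in $s^\delta\cO_\Lambda^N$.
\end{lem}

\begin{proof}
Let $\gamma$ be admissible, and let $\bar\gamma$ be the deformation with
\[
\Psi(\bar\gamma)=(0,b_1(\gamma),\dots,b_{N-2}(\gamma),r(\gamma)).
\]
It is a $\cK_\Lambda$-point of $C\times\A^1$. Since $C\to\A^{N-2}$ is \'etale, its first component is an $\cO_\Lambda$-point of $C$. Therefore $p(\bar\gamma)\in s^d\cO_\Lambda$ for any $p\in B_b[r]$ of degree $\le d$ in $r$.

Let $\xi$ be the vector field on $\{\Delta\ne0\}$ with $d\Psi(\xi)=(1,0,\dots,0)$. As $f(\gamma)$ is nilpotent, Taylor's formula gives a finite sum
\[
x_j(\gamma)=x_j(\bar\gamma)+\sum_{k\ge1}\frac1{k!}\,(\xi^kx_j)(\bar\gamma)\,f(\gamma)^k .
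\]
By induction on $k\ge1$ we have $\xi^kx_j=P_{jk}/\Delta^{2k}$, where $P_{jk}$ is a polynomial of degree $\le\kappa k$ and $\kappa$ depends only on $\Psi$. The restriction of $\xi^kx_j$ to $X_b$ thus has degree $\le\kappa\delta k$ in $r$. If $L\ge\kappa\delta$, then all terms with $k\ge1$ belong to $\cO_\Lambda$, while $x_j(\bar\gamma)\in s^\delta\cO_\Lambda$.
\end{proof}

\begin{nota}\label{nota-jets}
Fix such an $L$. Let $D$ be the largest degree of a component of $\Psi$, and put $K=L+D\delta$. Consider the vector space
\[
J=s^\delta\cO^N/s^{-K-1}\cO^N=\Bigl\{\gamma=\sum_{i=-K}^{\delta}v_is^i\ :\ v_i\in\kk^N\Bigr\}.
\]
The group $G$ acts on it by $\gamma(s)\mapsto\gamma(\lambda s)$, so that $v_i$ has weight $i$. For $i\ge-L$ the coefficient of $s^i$ in $\Psi(\gamma)$ depends only on the image of $\gamma$ in $J$. Let $F_i$ be the coefficient of $s^i$ in $f(\gamma)$. It is a function on $J$ of weight $i$. Put
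\[
Z=\{F_i=0\ \text{ for all } i\ge-L\}\subset J .
\]
Let $J^\circ\subset J$ be the open set where each of the $N$ components of $\gamma$ has degree $\ge0$ in $s$, and let $Z^\circ=Z\cap J^\circ$. Since $\eta\in\TT$, the set $J^\circ$ contains
\[
\cP=\{\eta+v_1s+\dots+v_\delta s^\delta\}.
\]
We view $\cP$ as a $G$-module whose origin is the constant curve $\eta$. The class of the origin is
\[
\varepsilon=([\delta]!)^N .
\]
\end{nota}

\begin{sit}\label{sit-functional}
The functions $F_{-L},\dots,F_0$ vanish identically on $\cP$. To remove this excess we thicken $\cP$. Choose $\nu\in\kk^N$ with $df_\eta(\nu)\ne0$, and let $U\subset J$ be spanned by $\nu s^{-L},\dots,\nu s^0$. At any $\gamma\in\cP$ the derivative of $F_i$ in the direction $\nu s^j$ is the coefficient of $s^{i-j}$ in the polynomial $df_\gamma(\nu)$. It vanishes for $i<j$ and equals $df_\eta(\nu)$ for $i=j$. Hence $dF_{-L},\dots,dF_0$ restrict to a basis of $U^*$.

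It follows that $\cP$ is open and closed in the zero scheme of $F_{-L},\dots,F_0$ on $\cP+U$. Let $W$ be obtained from $(\cP+U)\cap J^\circ$ by deleting the rest of this zero scheme. Then $W$ is smooth and invariant, and
\begin{equation}\label{eq-W}
F_{-L},\dots,F_0\quad\text{cut out $\cP$ transversally in $W$.}
\end{equation}
In particular $Z\cap W$ is closed in $\cP$. Let $\iota:W\to J^\circ$ be the embedding. We define an $R$-linear map
\[
c:\ \hh^G(Z^\circ)\xrightarrow{\ \iota^!\ }\hh^G(Z\cap W)\longrightarrow\hh^G(\cP)=R .
\]
None of the geometric choices made so far depends on $q$ or $M$.
\end{sit}

\begin{lem}[Key Lemma]\label{key}
If $M\ge\ord\varepsilon$, then the image of $c$ is not contained in the ideal $(\varepsilon)$.
\end{lem}

\begin{proof}
Conditions \eqref{eq-admissible} require the vanishing of certain coefficients of $s^i$ in $\Psi(\gamma)$, all with $i\ge-L$. They define a closed invariant subscheme $\Theta'\subset Z$ containing $\gamma_0$.

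\emph{The scheme $\Theta'$ is smooth at $\gamma_0$.} Let $\Lambda\to\Lambda'$ be a surjection of finite local algebras. A $\Lambda'$-point of $\Theta'$ centered at $\gamma_0$ is represented by an admissible deformation $\gamma'$. Lift $\Psi(\gamma')$ to an element over $\Lambda$ obeying the bounds in \eqref{eq-admissible}. This lift has the form $\Psi(\gamma)$, where $\gamma$ is an admissible deformation lifting $\gamma'$. By Lemma \ref{lem-bounded}, $\gamma$ defines a $\Lambda$-point of $J$, and so of $\Theta'$. This proves smoothness. Let $\Theta$ be the irreducible component of $\Theta'$ through $\gamma_0$. It is invariant, and its tangent space at $\gamma_0$ is the image in $J$ of
\[
T=\Gamma^{-1}\bigl(s^{-L-1}\cO\oplus\cO^{N-2}\oplus s\,\cO\bigr).
\]

\emph{The varieties $\Theta$ and $W$ are transversal at $\gamma_0$.} The matrix $\Gamma$ preserves $s\kk[s]^N$, so $\cK^N=s\kk[s]^N\oplus\Gamma^{-1}\cO^N$. By the choice of $\delta$ this gives
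\[
s^\delta\cO^N=T_{\gamma_0}\cP\oplus\Gamma^{-1}\cO^N .
\]
The subspace $T_1=\Gamma^{-1}(s^{-L-1}\cO\oplus\cO^{N-1})$ of $T$ has codimension $L+1$ in $\Gamma^{-1}\cO^N$. The forms $dF_{-L},\dots,dF_0$ vanish on $T_{\gamma_0}\cP\oplus T_1$ and are a basis of $U^*$. Hence $s^\delta\cO^N=T_{\gamma_0}\cP\oplus U\oplus T_1$, which proves transversality.

\emph{As a set, $\Theta\cap W$ is the curve $\ell=\{\gamma_0(\lambda s):\lambda\in\kk\}$.} Indeed, a point $\gamma$ of $\Theta\cap W$ lies in $\cP$. For a polynomial curve with $\gamma(0)=\eta$, conditions \eqref{eq-admissible} say that
\[
\Psi(\gamma(s))=\Psi(\eta)+(0,\dots,0,\lambda s)=\Psi(\gamma_0(\lambda s))
\]
for some $\lambda\in\kk$. Since $\Psi$ is \'etale at $\eta$, the power series $\gamma(s)$ and $\gamma_0(\lambda s)$ coincide. The reverse inclusion is clear.

Now let $\alpha\in\hh^G(Z^\circ)$ be the restriction of the class of an equivariant resolution of $\Theta$, chosen to be an isomorphism over the smooth locus. Then $\iota^!\alpha$ comes from a class in $\hh^G(\ell)$. By transversality, this class restricts to the fundamental class of the orbit $\ell\setminus\{\eta\}$. Localization yields
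\[
c(\alpha)\equiv[\ell]\pmod{\varepsilon}.
\]
The curve $\gamma_0$ has nonzero velocity at $s=0$, so one of the coordinates of $v_1$ maps $\ell$ isomorphically onto $\A^1$. Thus $\ell$ is the graph of an equivariant map from a coordinate line of weight one to the span of the other coordinate lines. Therefore $[\ell]$ is the image in $R$ of the series $\varepsilon/e_1$. Its order is $\ord\varepsilon-1\le M$, and so $c(\alpha)\notin(\varepsilon)$.
\end{proof}

\section{Criterion}\label{sec-criterion}

\begin{defi}\label{def-negligible}
Let $f\in\kk[x_1,\dots,x_N]$ be a nonzero polynomial in which every variable occurs. For a weight $a$ put $h=\deg_af\ge1$ and $V_a=\{f^a=0\}\subset\A^N$, where $G$ acts on $\A^N$ with weights $a_1,\dots,a_N$. We say that $a$ is \emph{negligible} for $f$ if
\[
[h-1]!\cdot\ii(V_a)\subset([a]!)
\]
for all sufficiently large $q$ and all $M$.
\end{defi}

\begin{thm}\label{crit}
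Let $f$ be irreducible and non-degenerate, and let every variable occur in $f$. If all weights are negligible for $f$, then $X=\{f=0\}$ is rigid.
\end{thm}

\begin{proof}
We may assume that $N\ge2$; then $X$ meets $\TT$. Suppose that $X$ is not rigid, and adopt the notation of Section \ref{sec-orbits}. Choose $q$ so large that the inclusion in Definition \ref{def-negligible} holds for the finitely many weights with all $a_j\le\delta$. Then choose $M\ge\ord\varepsilon$. We shall show that the image of $c$ lies in $(\varepsilon)$, contrary to Lemma \ref{key}.

For $a\in\{0,\dots,\delta\}^N$ let $J_a\subset J$ be the subspace where the $j$th component of $\gamma$ has degree $\le a_j$ for each $j$. For $i\ge0$ let $y^{(i)}$ be the vector whose $j$th entry is the coefficient of $s^{a_j-i}$ in this component. Let $\pi_a=y^{(0)}:J_a\to\A^N$. Then $J^\circ$ is the disjoint union of the strata $J_a^*=\pi_a^{-1}(\TT)$. Moreover, $J_a\cap J^\circ$ is the union of the $J^*_{a'}$ with $a'\le a$ componentwise.

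Let $a\ne0$ and $h=\deg_af$. On $J_a$ we have $F_i=0$ for $i>h$, $F_h=f^a\circ\pi_a$, and
\begin{equation}\label{eq-linear}
F_{h-i}=(df^a)_{y^{(0)}}\bigl(y^{(i)}\bigr)+\bigl(\text{a polynomial in }y^{(0)},\dots,y^{(i-1)}\bigr)
\end{equation}
for $1\le i\le h+L$. All the $y^{(i)}$ appearing here are coordinates on $J_a$, because $h+L\le K$. Thus $Z\cap J_a$ is the zero locus of the equivariant map
\[
(F_{-L},\dots,F_{h-1}):\pi_a^{-1}(V_a)\to E_a,
\]
where $E_a$ is the module with weights $-L,\dots,h-1$. Let $0^!$ be the refined Gysin map for the origin of $E_a$, and define
\[
\Phi_a=0^!\circ\pi_a^*:\ \hh^G(V_a)\to\hh^G(Z\cap J_a).
\]

By non-degeneracy, $df^a$ does not vanish on $V_a\cap\TT$. So \eqref{eq-linear} shows that over $\TT$ the above map to $E_a$ is smooth, and that $Z\cap J_a^*\to V_a\cap\TT$ is a tower of torsors under vector bundles. The restriction of $\Phi_a(\beta)$ to $Z\cap J_a^*$ is the pull-back of $\beta|_{V_a\cap\TT}$ along this tower. By localization and homotopy, every class on $Z\cap J_a^*$ arises in this way. We now apply localization repeatedly, by descending induction on $\sum a_j$. It follows that $\hh^G(Z^\circ)$ is generated by the images of the $\Phi_a$, $a\ne0$, together with the classes supported on $J_0$.

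We have $J_0\cap\cP=\{\eta\}$, so $c$ takes the classes supported on $J_0$ into $(\varepsilon)$. It remains to compute $c(\Phi_a\beta)$. Let $\bar\beta\in\ii(V_a)$ be the image of $\beta$. The push-forward of $\pi_a^*\beta$ to $J$ is $e(J/J_a)\,\bar\beta\cdot[J]$. The maps $\iota^!$ and $0^!$ commute with each other and with push-forwards. Hence $c(\Phi_a\beta)$ equals $e(J/J_a)\,\bar\beta$ times the push-forward to $\cP$ of the class $0^![W]$ cut out on $W$ by $F_{-L},\dots,F_{h-1}$. By \eqref{eq-W}, cutting by $F_{-L},\dots,F_0$ gives $[\cP]$. Cutting further by $F_1,\dots,F_{h-1}$ multiplies this by $e_1\cdots e_{h-1}$. Therefore
\[
c(\Phi_a\beta)=e(J/J_a)\,[h-1]!\;\bar\beta .
\]
As $a$ is negligible, this is a multiple of $e(J/J_a)\,[a]!=\varepsilon$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-proof}

In view of Proposition \ref{prop-easy} and Theorem \ref{crit}, it only remains to establish the following.

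\begin{prop}\label{prop-negligible}
Let $g\in\kk[I]$ be a core of $f$. If none of the conditions \textup{(a)}, \textup{(b)}, \textup{(c)} holds, then every variable occurs in $f$ and all weights are negligible for $f$.
\end{prop}

We first treat the core itself, and then restore the deleted variables one at a time.

\begin{lem}\label{lem-core}
Under the assumptions of Proposition \textup{\ref{prop-negligible}}, all weights are negligible for $g$.
\end{lem}

\begin{proof}
Since $g$ is a core and (a) fails, $g$ has degree $\ge2$ in each variable of $I$. Let $a$ be a weight, $h=\deg_ag$, $V_a=\{g^a=0\}$, and $q>\sum a_j$. Let $m$ be the power of $2$ such that $m\le\max a_j<2m$, and put
\[
S=\{x_j\in I: a_j\ge m\},\qquad\mu=\ord e_m .
\]
The product $[a]!$ has $\sum a_j<q$ factors $e_i$, all with $i<2m$. Exactly $|S|$ of them equal $e_m$, and the others have order $\le\mu/q$. Hence
\begin{equation}\label{eq-orders}
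\ord[a]!<q\mu=\ord e_{2m}\qquad\text{and}\qquad\ord[a]!<(|S|+1)\,\mu .
\end{equation}

We have $h\ge2\max a_j\ge2m$. If $h>2m$, then $[h-1]!$ contains the factor $e_{2m}$, and we are done by \eqref{eq-orders}.

Let $h=2m$. Then all variables of $S$ have weight $m$, the total degree of $g$ in these variables is $2$, and the variables occurring in the coefficients of $Q_S$ have weight zero. Let $V'$ be the coordinate subspace spanned by the variables of weights $m$ and $0$. The restriction of $g^a$ to $V'$ is $Q_S$.

Suppose that $Q_S$ is anisotropic. Lemmas \ref{lem-restrict} and \ref{lem-aniso} give $\ii(V_a)\subset(e_m^{|S|})$. The product $[2m-1]!$ supplies one more factor $e_m$, and we conclude by \eqref{eq-orders}.

Suppose finally that $S$ is isotropic. Then $|S|\ge2$. As (b) and (c) fail, $|S|=2$ and all other variables occur in $Q_S$. So they have weight zero, and $[a]!=([m]!)^2$. Give these variables general values and choose a general line through the origin in the plane of the variables of $S$. By Lemma \ref{lem-restrict} we get $\ii(V_a)\subset(e_m)$. Since $\ord e_{m+i}=\ord e_i$ for $0<i<m$, we have
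\[
\ord\bigl([2m-1]!\,e_m\bigr)=2\ord[m]! .
\]
Thus $a$ is negligible in this case as well.
\end{proof}

\begin{lem}\label{lem-linear}
Let $f=xg+p$, where $g,p\in\kk[z_1,\dots,z_t]$, $t\ge0$ and $g\ne0$. Suppose that every $z_j$ occurs in $g$ and that all weights are negligible for $g$. Then all weights are negligible for $f$.
\end{lem}

\begin{proof}
Let $a=(w,a')$, where $w$ is the weight of $x$. Put $h=\deg_af$ and $V_a=\{f^a=0\}$.

If $a'=0$, then $h=w$ and $f^a=xg$. Applying Lemma \ref{lem-restrict} to a line $z=z^0$ with $g(z^0)\ne0$, we get $\ii(V_a)\subset(e_w)$. Since $[w-1]!\,e_w=[a]!$, the weight $a$ is negligible.

Let now $a'\ne0$. Put $h'=\deg_{a'}g$ and $V'=\{g^{a'}=0\}\subset\A^t$. For large $q$ we have
\begin{equation}\label{eq-induction}
[h'-1]!\cdot\ii(V')\subset([a']!).
\end{equation}
The divisor of $g^{a'}$ has class $e_{h'}\in\ii(V')$, so $[h']!\in([a']!)$. Clearly $h\ge w+h'$. If $h>w+h'$, then by \ref{factorials} the element $[h-1]!$ is a multiple of $[w]!\,[h']!$, and hence of $[a]!$.

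Suppose that $h=w+h'$. Then $f^a=xg^{a'}+p_1$ with $p_1\in\kk[z]$. The open subset $V_a\setminus(\A^1\times V')$ projects isomorphically onto $\A^t\setminus V'$, so its $\hh^G$ is generated by the fundamental class. This class is the restriction of the class of the divisor of $f^a$, whose image in $R$ is $e_h$. By localization and homotopy,
\[
\ii(V_a)\subset(e_h)+\ii(\A^1\times V')=(e_h)+\ii(V').
\]
Here $[h-1]!\,e_h=[h]!$ is a multiple of $[w]!\,[h']!$, hence of $[a]!$. Also $[h-1]!$ is a multiple of $[w]!\,[h'-1]!$, so that $[h-1]!\cdot\ii(V')\subset([a]!)$ by \eqref{eq-induction}.
\end{proof}

\begin{proof}[Proof of Proposition \textup{\ref{prop-negligible}}]
Every variable of $I$ occurs in $g$, and all weights are negligible for $g$ by Lemma \ref{lem-core}. If $I$ is empty, both statements are vacuous. The polynomial $f$ is obtained from $g$ by finitely many steps $g\mapsto xg+p$. Each step preserves the first property, and by Lemma \ref{lem-linear} it preserves the second one. This proves the proposition, and with it Theorem \ref{main}.
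\end{proof}

\begin{rem}
Several ingredients of the proof are borrowed from other subjects. The space of polynomial curves with its $\G_m$-action, and the resulting products of Euler classes, are familiar from Givental's work \cite{Giv}. The stratification in Section \ref{sec-criterion} is the one used for zeta functions of non-degenerate polynomials \cite{DH}. The theory $\hh$ is an algebraic form of Morava $K$-theory. The idea of using Morava $K$-theory of large height to count curves with automorphisms modulo $p$ is due to Abouzaid and Blumberg \cite{AB}; see also \cite{AMS}. Chow groups would not suffice for our argument. There $e_i=i\psi$, so the Euler class of a single equation cannot absorb those of arbitrarily many variables, as $e_{2m}$ does in \eqref{eq-orders}.
\end{rem}

\end{document}
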